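# Matching a random graph to an adversarial one in polynomial time

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a polynomial-time additive approximation scheme for graph matching when one graph is random, with average degree at least $n^{\gamma}$, and the other is an arbitrary graph of comparable density, chosen after seeing the first. A small constant fraction of the edges of the random graph may also be corrupted. This gives polynomial-time matching of correlated random graphs under a constant fraction of adversarial edits. For correlated Wigner matrices with corrupted $\beta n\times\beta n$ principal minors, efficient recovery was known for $\beta=o(\log^{-20}n)$. We obtain almost exact recovery for every $\beta<1/4$ and show that it is impossible for $\beta>1/4$.

## 1. Introduction

For graphs $G,H$ on $[n]$ and a permutation $\pi$, let $\operatorname{ov}(\pi)$ be the number of edges of $G$ that $\pi$ maps to edges of $H$. Graph matching asks to maximize $\operatorname{ov}$. This is equivalent to computing the edit distance $e(G)+e(H)-2\max_\pi\operatorname{ov}(\pi)$.

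### Previous results

*Worst-case inputs.* Arora, Frieze and Kaplan [AFK] achieve additive error $\varepsilon n^2$ in time $n^{O(\varepsilon^{-2}\log n)}$. Dahan, Grohe, Neuen and Novotný [DGNN] replace $\log n$ by the VC dimension, which is still $\Theta(\log n)$ for $G(n,1/2)$. For sparse graphs, O'Donnell, Wright, Wu and Zhou [OWWZ] show that matching nearly isomorphic graphs is hard under Feige's hypothesis.

*Random noise.* Two Erdős–Rényi graphs with edge correlation $\rho$ can be matched in polynomial time, down to logarithmic degree, if $\rho^2$ exceeds Otter's constant $0.338\ldots$ [MWXY]. Ding and Li handle every constant $\rho>0$, for Wigner matrices [DL1] and for graphs of polynomial average degree [DL2].

*Adversarial noise.* Ameen and Hajek [AH] tolerate a constant fraction of corrupted vertices, using estimators not known to be efficient. Li [Li] asks whether efficient matching can withstand a small fraction of adversarial perturbations, and answers this in part. His algorithm recovers the matching of correlated Wigner matrices when a $\beta n\times\beta n$ principal minor of each is corrupted, with $\beta=o(\log^{-20}n)$. To our knowledge, no polynomial-time algorithm was known to tolerate a constant fraction of adversarial edits, even starting from two identical copies of $G(n,1/2)$.

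### New results

"Whp" means with probability $1-o(1)$. All algorithms are randomized and succeed whp over their own coins.

**Theorem 1.** *Fix $\gamma,\varepsilon\in(0,1)$. There are $\eta>0$ and a polynomial-time algorithm such that, for $n^{\gamma-1}\le p\le1/2$, whp $G_0\sim G(n,p)$ has the following property. For every $G$ differing from $G_0$ in at most $\eta n^2p$ pairs, and every $H$ with at most $n^2p/\varepsilon$ edges, the algorithm on input $(G,H,p)$ finds $\hat\pi$ with*
$$\operatorname{ov}(\hat\pi)\ge\max_\pi\operatorname{ov}(\pi)-\varepsilon n^2p.$$

Call a matrix *admissible* if it is symmetric, with zero diagonal and entries in $[-1,1]$. Put
$$\operatorname{val}(\pi;I,I')=\sum_{i\in I,\,k\in I'}A_{ik}B_{\pi i,\pi k},\qquad \operatorname{val}(\pi)=\operatorname{val}(\pi;[n],[n]).$$

**Theorem 2 (dense quadratic assignment).** *For every $\varepsilon>0$ there are $\eta>0$ and an algorithm running in time $n^{\operatorname{poly}(1/\varepsilon)}$ with the following property. Let $Z$ be a random admissible matrix with independent mean-zero entries above the diagonal. Whp, for all admissible $A,B$ with $\|A-Z\|_F\le\eta n$, the algorithm maximizes $\operatorname{val}$ within $\varepsilon n^2$.*

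**Corollary 3 (recovery under edits).** *Fix $\gamma,\varepsilon\in(0,1)$, $\rho\in(0,1]$ and $\theta\in[0,1)$. There is $\eta>0$ such that the following holds for $n^{\gamma-1}\le p\le 1/2$. Let $G_0,H_0$ be $G(n,p)$ graphs that are $\rho$-correlated under a uniform hidden permutation $\pi$, and put $W=\rho p(1-p)\binom n2$. An adversary who knows everything edits up to $\eta n^2p$ pairs of $G_0$ and up to $\theta W$ pairs of $H_0$. Then whp a polynomial-time algorithm recovers $\pi$ on at least $(\sqrt{1-\theta}-\varepsilon)n$ vertices.*

*If $p=o(1)$ and $\theta>1$ is fixed, no estimator recovers a positive fraction of $\pi$.*

**Theorem 4 (Li's model).** *Fix $\rho\in(0,1]$. Let $X,Y$ be Gaussian Wigner matrices that are $\rho$-correlated under a hidden permutation $\pi$. An adversary who knows everything overwrites a principal minor of size at most $\beta n$ in each.*

1. *For fixed $\beta<1/4$, a polynomial-time algorithm whp recovers $\pi$ on all but $o(n)$ vertices.*
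2. *For $\beta\le\rho/13$, a polynomial-time algorithm whp recovers $\pi$ exactly.*
3. *For fixed $\beta>1/4$, no estimator achieves the guarantee in part 1.*

The exponents in the running times are large, and $\eta$ is small. We do not obtain an approximation scheme for two worst-case graphs. The restriction on $p$ in Theorem 1 is probably necessary: for $p=n^{-1+o(1)}$ there is low-degree evidence of hardness at small constant correlation, even with random noise [DDL].

### The idea

Our starting point is the idea that Huang, Jiao, Li and Li [HJLL] use for geometric graphs, building on [DL1, DL2]. They guess $K=O(1)$ matched seeds $(s_a,s_a')$ and count paths whose vertices are decorated by seeds. The number of decorations grows with an arbitrarily large base $K$, which amplifies any constant correlation.

If repeated vertices are allowed, summing over all decorations amounts to iterating the operator
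$$X\longmapsto\sum_{a\le K}\operatorname{diag}(A_{s_a})\,A\,X\,B\operatorname{diag}(B_{s_a'}),$$
where $A_s$ is row $s$ of $A$. Moment calculations for its powers are unavailable when $B$ is adversarial, so we study the singular values of such an operator instead.

The seeds split one random matrix into many, and these form a quantum expander. This forces the operator, after a convex cleaning step, to have only $O(1)$ large singular values, whatever $B$ is. Every good alignment correlates with the corresponding singular vectors, and their large entries give a list of $O(n)$ candidate pairs.

**Conventions.** A *list* is a set of pairs of indices. $J$ is the all-ones matrix. Matrices and tuples of matrices carry the Frobenius inner product and norm $\|\cdot\|_F$, and $\|\cdot\|$ is the operator norm. We treat semidefinite programs and eigenvectors as computed exactly; inverse-polynomial accuracy suffices and changes only constants.

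## 2. From quantum expanders to short lists

Let $U=(U_s)$ be a finite tuple of real $N\times N$ matrices. Put $\Gamma_U=\sum_s\operatorname{vec}(U_s)\operatorname{vec}(U_s)^\top$. For an $N^2\times N^2$ matrix $\Gamma$, define
$$\Phi_\Gamma(X)_{ij}=\sum_{k,l}\Gamma_{ik,jl}X_{kl}.$$
Then $\Gamma=\Gamma_U$ gives the map $\Phi_U(X)=\sum_sU_sXU_s^\top$, and $\Gamma=\mathrm{Id}/N$ gives $\Omega(X)=\operatorname{tr}(X)\,\mathrm{Id}/N$. Among tuples of a fixed length, let
$$\mathcal K_\lambda=\{U:\ \|\Phi_\Gamma-\Omega\|\le\lambda\text{ for some }\Gamma\succeq\Gamma_U\}.$$
Equivalently, $U$ can be lengthened to a tuple with $\|\Phi_U-\Omega\|\le\lambda$. This is the quantum expander condition; see [Ha, P1]. We use two properties.

**(K1)** $\mathcal K_\lambda$ is compact, convex and symmetric, and contains $0$. By the Schur complement, projection onto it is a semidefinite program.

**(K2)** If $U\in\mathcal K_\lambda$, $|\sigma_s|\le1$ and $\|P_1\|,\|P_2\|\le1$, then $(\sigma_sP_1U_sP_2^\top)_s\in\mathcal K_\lambda$.

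To prove (K2), put $P=P_1\otimes P_2$ and $\Gamma'=P\Gamma P^\top+(\mathrm{Id}-PP^\top)/N$. Then $(\Phi_{\Gamma'}-\Omega)(X)=P_1(\Phi_\Gamma-\Omega)(P_2^\top XP_2)P_1^\top$.

**Lemma 5.** *Let $U,V\in\mathcal K_\lambda$ with $\lambda\le1$, and let $T(X)=\sum_sU_sXV_s^\top$. The $r$-th singular value of $T$ satisfies $\sigma_r(T)^2\le2(\lambda+r^{-1/2})$. In particular $\|T\|\le2$.*

*Proof.* We apply a Cauchy–Schwarz argument familiar from operator space theory (cf. [P1]) to $r$ singular vectors at once. Let $X_1,\dots,X_r$ and $Y_1,\dots,Y_r$ be orthonormal top right and left singular vectors of $T$. Stack them vertically into $rN\times N$ matrices $X$ and $Y$. With $\hat U_s=\mathrm{Id}_r\otimes U_s$,
$$r\sigma_r(T)\le\sum_s\operatorname{tr}(Y^\top\hat U_sXV_s^\top).$$

By the singular value decomposition, write $X=X'X''$ with
$$X'X'^\top=P:=(XX^\top)^{1/2},\qquad X''^\top X''=P':=(X^\top X)^{1/2}.$$
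Define $Y',Y'',Q,Q'$ likewise. Each of $P,P',Q,Q'$ has Frobenius norm $\sqrt r$. The $s$-th trace equals $\langle Y'^\top\hat U_sX',\,Y''V_sX''^\top\rangle$, so
$$r^2\sigma_r(T)^2\le\langle Q,(\mathrm{id}\otimes\Phi_U)(P)\rangle\cdot\langle Q',\Phi_V(P')\rangle.$$
Both factors are sums of squares, and they only increase when the tuples are lengthened. Hence the second is at most $2r$. The first is at most $\lambda r+\langle\bar Q,\bar P\rangle/N$, where $\bar P,\bar Q\succeq0$ are the $r\times r$ matrices of traces of the $N\times N$ blocks of $P,Q$.

For a unit vector $a\in\mathbb R^r$,
$$a^\top\bar Pa\le\sqrt N\,\|P(a\otimes\mathrm{Id})\|_F=\sqrt N\,\Big\|\sum_la_lX_l\Big\|_F=\sqrt N.$$
Also $\operatorname{tr}\bar P=\operatorname{tr}P\le\sqrt{Nr}$, because $P$ has rank at most $N$. Thus $\|\bar P\|_F^2\le N\sqrt r$, and the same holds for $\bar Q$. The first factor is therefore at most $\lambda r+\sqrt r$. ∎

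**Proposition 6.** *For $\delta\in(0,1]$ there are $\lambda,c,C>0$, with $1/\lambda,1/c,C$ polynomial in $1/\delta$, and a polynomial-time algorithm with the following property. Given tuples with $\|U\|_F,\|V\|_F\le\sqrt N$, it outputs a list $L$ with $|L|\le CN$. Whenever partial permutation matrices $\Pi_1,\Pi_2$ satisfy*
$$\langle\Pi_1^\top U\Pi_2,V\rangle\ge\delta N,\qquad\operatorname{dist}(\Pi_1^\top U\Pi_2,\mathcal K_\lambda)\le\delta\sqrt N/4,$$
*the list contains at least $cN$ of the nonzero positions of $\Pi_1$.*

*Proof.* Put $t=2/\delta$, $\alpha=\delta^4/16$, $\lambda=\alpha^2/16$ and $r=\lceil\lambda^{-2}\rceil$. Let $\tilde V$ be the projection of $V$ onto $t\mathcal K_\lambda$, and $\tilde U$ the projection of $U$ onto $t^2\mathcal K_\lambda$. Form $T$ from $\tilde U/t^2$ and $\tilde V/t$, and let $\mathcal P$ project onto its top $r$ left singular vectors. Output
$$L=\{(i,j):\|\mathcal P(e_ie_j^\top)\|_F\ge\alpha/(8\sqrt N)\}.$$
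Since $\operatorname{tr}\mathcal P=r$, we have $|L|\le64rN/\alpha^2$.

The optimality condition for a projection gives $\|V-\tilde V\|_F\le\sqrt N$ and, for all $Z\in\mathcal K_\lambda$,
$$t\langle V-\tilde V,Z\rangle\le\langle V-\tilde V,\tilde V\rangle\le\|V\|_F^2/4\le N/4.$$
Hence $\langle\Pi_1^\top U\Pi_2,V-\tilde V\rangle\le N/(4t)+\delta N/4$. In the same way $t^2\langle U-\tilde U,Z\rangle\le N/4$. Since $\Pi_1\tilde V\Pi_2^\top\in t\mathcal K_\lambda$ by (K2), this gives $\langle\Pi_1^\top(U-\tilde U)\Pi_2,\tilde V\rangle\le N/(4t)$. Therefore
$$\langle\Pi_1,T\Pi_2\rangle=t^{-3}\langle\Pi_1^\top\tilde U\Pi_2,\tilde V\rangle\ge t^{-3}\delta N/2=\alpha N.$$

Lemma 5 gives $\|T\|\le2$ and $\sigma_r(T)\le\alpha/2$. Thus $\alpha N\le2\sqrt N\|\mathcal P\Pi_1\|_F+\alpha N/2$, so $\|\mathcal P\Pi_1\|_F\ge\alpha\sqrt N/4$.

Let $y=\mathcal P\Pi_1/\|\mathcal P\Pi_1\|_F$. Its entries sum to at least $\alpha\sqrt N/4$ over the positions of $\Pi_1$. Since $|y_{ij}|\le\|\mathcal P(e_ie_j^\top)\|_F$, the positions outside $L$ contribute at most $\alpha\sqrt N/8$. By Cauchy–Schwarz, at least $\alpha^2N/64$ positions lie in $L$. ∎

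## 3. Decorated random matrices expand

Let $f_1,\dots,f_N,h_1,\dots,h_N\in\mathbb R^K$ have norm at most one. The *decoration* of an $N\times N$ matrix $R$ is the tuple
$$R^{f,h}=\Big(\big(f_i(a)R_{ik}h_k(b)\big)_{i,k}\Big)_{a,b\le K}.$$
It is linear in $R$, and $\|R^{f,h}\|_F\le\|R\|_F$. Write $M_{ij}=\langle f_i,f_j\rangle$ and $M'_{kl}=\langle h_k,h_l\rangle$. Let $D_i$ and $D_k'$ be the diagonal matrices formed from row $i$ of $M$ and row $k$ of $M'$. Put $q=2\lceil\log N\rceil$.

The next proof uses a trace-positivity argument of Haagerup–Thorbjørnsen and Pisier; see [P2].

**Lemma 7.** *Let $R_{ik}=\xi_{ik}w_{ik}$, with fixed $w_{ik}\ge0$ and independent uniform signs $\xi_{ik}$. Suppose that $\mathbb E\|R\|^q\le a^q$ and $\mathbb E\|D_iRD_k'\|^q\le b^q$ for all $i,k$. Then $U=R^{f,h}$ satisfies $\|\Phi_U-\mathbb E\Phi_U\|\le4e^2ab$ with probability at least $1-N^{-2}$.*

*Proof.* The operator $\Phi_U$ has matrix entries $M_{ij}R_{ik}R_{jl}M'_{kl}$. So $\Phi_U-\mathbb E\Phi_U$ is the off-diagonal part of a quadratic form in the signs. Let $\Psi$ have entries $M_{ij}R_{ik}R'_{jl}M'_{kl}$, where $R'$ is an independent copy of $R$. Decoupling gives
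$$\mathbb E\|\Phi_U-\mathbb E\Phi_U\|^q\le4^q\,\mathbb E\|\Psi\|^q.$$
Indeed, split the signs at random into two classes. The off-diagonal part is four times the average, over splits, of the sum of terms whose first sign is in the first class and second sign is in the second. Each such sum is distributed as a conditional expectation of $\Psi$, so Jensen's inequality applies.

With indices taken cyclically,
$$\mathbb E\operatorname{tr}(\Psi\Psi^\top)^{q/2}=\sum_{(i_t,k_t)}\mathbb E\Big[\prod_{t\le q/2}R_{i_tk_t}R_{i_{t+1}k_t}\Big]\;\mathbb E\operatorname{tr}\prod_{t\le q/2}(D_{i_t}R'D'_{k_t})(D_{i_{t+1}}R'D'_{k_t})^\top.$$
The first expectations are nonnegative and sum to $\mathbb E\operatorname{tr}(RR^\top)^{q/2}\le Na^q$. By Hölder's inequality, each second expectation is at most $Nb^q$. Hence $\mathbb E\|\Psi\|^q\le N^2(ab)^q\le(eab)^q$. Markov's inequality finishes the proof. ∎

For sparse matrices we use the following theorem.

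**Theorem (Le, Levina, Vershynin [LLV, Theorem 1.1]).** *Consider a random graph on $v$ vertices with independent edges of probabilities $p_{ij}$, and put $\bar d=v\max p_{ij}$. For every $u\ge1$, the following holds with probability at least $1-v^{-u}$. Take any set of at most $10v/\bar d$ vertices and reduce the weights of their edges arbitrarily. If the resulting matrix $A'$ has maximum degree $d'$, then $\|A'-\mathbb EA\|\le Cu^{3/2}(\sqrt{\bar d}+\sqrt{d'})$, with $C$ absolute.*

**Lemma 8.** *There is an absolute constant $C_0$ such that the following hold for fixed $K$, fixed $\zeta>0$ and $\lambda\ge C_0/\sqrt K$, uniformly as $N\to\infty$.*

*(a) Let $R$ have independent mean-zero entries in $[-1,1]$. Suppose every row of $M$ and of $M'$ has squared norm at most $2N/K$. Then whp $\operatorname{dist}(R^{f,h}/\sqrt N,\mathcal K_\lambda)\le\zeta\sqrt N$.*

*(b) Split $[N]$ into $K$ classes of size $m$, and let $f_i$ be the basis vector indicating the class of $i$. Let $R$ have independent entries, each either zero or a centered Bernoulli$(p)$ variable, with $p\le1/2$. If $mp\ge D_0(K,\zeta)$, then whp $\operatorname{dist}(R^{f,f}/\sqrt{2Np},\mathcal K_\lambda)\le\zeta\sqrt N$.*

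*Proof.* In each case let $\varphi(R)=(\operatorname{dist}-\zeta\sqrt N/2)_+$, with the distance from the statement. It suffices to show $\mathbb E\varphi(R)=o(\sqrt N)$. Since $\varphi$ is convex, we may replace $R$ by any $R^*$ with $\mathbb E[R^*\mid R]=R$. For the choices below, $\mathbb E\varphi(R^*)^2\le N$ because $0\in\mathcal K_\lambda$. So it suffices to show that $\varphi(R^*)=0$ whp.

(a) Take $R^*$ to have independent uniform sign entries. Comparison with a Gaussian matrix, the Chevet–Gordon inequality and Gaussian concentration (see [V]) give
$$(\mathbb E\|DR^*D'\|^q)^{1/q}\le C(\|D\|_F+\|D'\|_F+\sqrt q)$$
for all contractions $D,D'$. So Lemma 7 applies to $R^*/\sqrt N$ with $a=O(1)$ and $b=O(K^{-1/2})$. For its decoration $U$, the matrix $\mathbb E\Gamma_U$ is diagonal with entries at most $1/N$. Thus $\Gamma=\Gamma_U+\mathrm{Id}/N-\mathbb E\Gamma_U$ certifies $U\in\mathcal K_\lambda$ whp.

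(b) Take each entry of $R^*$ to be a difference of two independent Bernoulli$(p)$ variables. Then $R^*$ consists of independent signs on a random support of density $p'=2p(1-p)\in[p,2p]$. Put $\mu=mp'$. Call a row or column *heavy* if it has more than $2\mu$ nonzero entries in some class. This has probability at most $Ke^{-\mu/3}$. Obtain $R^\circ$ by zeroing all heavy rows and columns.

The rows are independent, and so are the columns. For large $D_0$, the number of heavy rows has mean and variance at most $K^2\mu e^{-\mu/3}/p'\le1/p'$. By Chebyshev's inequality it exceeds $5/p'$ with probability $O(1/m)$. So the event $\mathcal H$ that at most $10/p'$ rows and columns are heavy holds whp.

The number of nonzero entries in a row, times the indicator that the row is heavy, has mean at most $2Np'(Ke^{-\mu/3})^{1/2}$ and variance $O((Np')^2)$. Hence whp
$$\|R^*-R^\circ\|_F^2\le\zeta^2N^2p'/4.$$
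It remains to show that the decoration $U$ of $R^\circ/\sqrt{Np'}$ lies in $\mathcal K_\lambda$ whp.

View the positive entries and the negative entries of $R^*$ as two bipartite random graphs with the same expectation. Apply [LLV] to each, both on the whole matrix and on each $m\times m$ block. On $\mathcal H$ our deletions are permitted. Let $\chi$ denote either $\|R^\circ\|/\sqrt{Np'}$ or the norm of a block of $R^\circ$ divided by $\sqrt\mu$. Then
$$\mathbb P(\mathcal H,\ \chi>Cu^{3/2})\le2m^{-u}\qquad(u\ge1).$$
Since $q\le3\log m$ for large $m$,
$$\mathbb E[\mathbf 1_{\mathcal H}\chi^q]\le2C^q\sum_{u\ge0}\big((u+1)^{3/2}e^{-u/3}\big)^q\le C'^q.$$
By Markov's inequality, whp the support is such that all these moments, conditional on the support, are at most $(eC')^q$.

Condition on such a support. The matrices $D_iR^\circ D_k'$ are exactly the blocks, so Lemma 7 gives $\|\Phi_U-\mathbb E\Phi_U\|=O(K^{-1/2})$ whp. Let $S$ be the $0/1$ support matrix of $R^\circ$. The map $\mathbb E\Phi_U-\Omega$ acts only on the diagonal of its argument, as the matrix $(S-p'J)/(Np')$. By [LLV] again, its norm is whp $O((Np')^{-1/2})=O(K^{-1/2})$. ∎

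## 4. Seeds in dense matrices

**Proposition 9.** *For $\delta\in(0,1]$ there are $\eta,c,C>0$, with $1/c,C$ polynomial in $1/\delta$, and an algorithm that, given admissible $A,B$, outputs lists of size at most $Cn$ in time $O(n^C)$. For $Z$ as in Theorem 2, whp the following holds for all $A,B,\pi$ and all sets $I,I'\subseteq S\subseteq[n]$. If*
$$\|(A-Z)_{S\times S}\|_F\le\eta n\quad\text{and}\quad\operatorname{val}(\pi;I,I')\ge\delta n^2,$$
*then some list contains at least $cn$ pairs $(i,\pi i)$ with $i\in I$.*

*Proof.* Take $\lambda$ from Proposition 6 for $\delta'=\delta^4/4$, and let $K=\lceil(C_0/\lambda)^2\rceil$. Enumerate all seeds $s_a,t_a,s_a',t_a'\in[n]$ for $a\le K$, and all $\sigma\in\{-1,0,1\}^{K\times K}$. For each choice, run Proposition 6 with $N=n$ on
$$U_{ab}=\frac{\sigma_{ab}\operatorname{diag}(A_{s_a})A\operatorname{diag}(A_{t_b})}{2K\sqrt n},\qquad V_{ab}=\frac{\operatorname{diag}(B_{s_a'})B\operatorname{diag}(B_{t_b'})}{K\sqrt n}.$$
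Both tuples have norm at most $\sqrt n$. To show that some choice works, take the $s_a,t_a$ independent and uniform, with $s'_a=\pi s_a$ and $t'_a=\pi t_a$. Let $\Pi_1,\Pi_2$ be the matrices of $\pi$ restricted to $I,I'$.

*Expansion.* Let $f_i=K^{-1/2}(Z_{is_a})_a$ and $h_k=K^{-1/2}(Z_{kt_b})_b$. Whp the seeds are distinct and their rows in $Z$ have pairwise inner products $o(n)$. Then $\sum_jf_jf_j^\top\preceq(2n/K)\mathrm{Id}$, and likewise for $h$. This gives the row condition in Lemma 8(a).

Condition on the seed rows of $Z$. The seed rows and columns have Frobenius norm $O(\sqrt{Kn})$. The rest of $Z$ is the sum of its upper and lower triangles, and Lemma 8(a) applies to each. By convexity, whp
$$\operatorname{dist}\big(Z^{f,h}/(2\sqrt n),\mathcal K_\lambda\big)\le\delta'\sqrt n/8.\tag{1}$$
By Markov's inequality, whp $Z$ is such that (1) holds for all but an $o(1)$ fraction of seed choices. This is the only property of $Z$ that we use.

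*Signal.* Let $Y_{ik}=A_{ik}B_{\pi i,\pi k}$ on $I\times I'$, and $Y_{ik}=0$ elsewhere. Choose $\sigma_{ab}=\operatorname{sgn}(YY^\top Y)_{t_bs_a}$, which vanishes unless $t_b\in I$ and $s_a\in I'$. Expanding the inner product gives
$$\langle\Pi_1^\top U\Pi_2,V\rangle=\frac1{2K^2n}\sum_{a,b}|(YY^\top Y)_{t_bs_a}|.$$
Each term in the sum is at most $n^2$. Since $\|Y\|\ge\delta n$, its mean is at least
$$n^{-2}\langle Y,YY^\top Y\rangle\ge n^{-2}\|Y\|^4\ge\delta^4n^2.$$
So the inner product is at least $\delta'n$ with probability at least $\delta^4/2$.

*Corruption.* Define $U^Z$ like $U$, with $Z$ in place of $A$. Let $E=A-Z$ on $S\times S$ and $E=0$ elsewhere. For $i,k,s,t\in S$,
$$|A_{is}A_{ik}A_{kt}-Z_{is}Z_{ik}Z_{kt}|^2\le3(E_{is}^2+E_{ik}^2+E_{kt}^2).$$
Hence $\mathbb E\|\Pi_1^\top(U-U^Z)\Pi_2\|_F^2\le9\eta^2n/4$. For small $\eta$, this norm exceeds $\delta'\sqrt n/8$ with probability at most $\delta^4/4$.

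So some choice of seeds satisfies all three estimates. By (K2), it meets the hypotheses of Proposition 6. ∎

## 5. Seeds in sparse graphs

Write $d=np\ge n^\gamma$, and let $A_0$ be the adjacency matrix of $G_0\sim G(n,p)$. By Chernoff's bound and [LLV], whp
$$\max\deg G_0\le2d,\qquad\|A_0-p(J-\mathrm{Id})\|\le C_*\sqrt d,\tag{2}$$
with $C_*$ absolute. Now most vertices are adjacent to no seed. We decorate with larger neighborhoods of the seeds, in the spirit of [MX].

**Proposition 10.** *Fix $\delta,\gamma\in(0,1)$ and $\kappa\ge4$. There are $p_0,\eta,c,C>0$ and a polynomial-time algorithm that, given $p$ and graphs $G,H$ of maximum degree at most $\kappa d$, outputs lists of size at most $Cn$. For $n^{\gamma-1}\le p\le p_0$, whp $G_0$ satisfies the following for all such $G,H$ and all $\pi,I$.*

*Suppose $G$ differs from $G_0$ on a set $E$ of at most $\eta nd$ pairs. Let $F$ consist of the common edges of $G_0$ and $G$ that $\pi$ maps into $H$. If $\sum_{y\in I}\deg_F(y)\ge\delta nd$, then some list contains at least $cn$ pairs $(y,\pi y)$ with $y\in I$.*

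*Proof.* In the analysis, relabel $H$ so that $\pi$ is the identity, and assume (2). The constants $c_i,C_1,\dots,C_4,\kappa_1,\delta_1,k,\eta$ below depend only on $\delta,\gamma,\kappa$. After them we choose $K$, then a large $D_0$, then a small $p_0$.

**Parameters.** Let $\Delta=\lfloor\kappa d\rfloor$, and let $j$ be the largest integer with $8K\Delta^j\le n$. Then $1\le j\le1/\gamma$, and maximality gives $\Delta^jp\ge1/(8K\kappa)$. Put
$$\ell=\lceil D_0/(\Delta^jp)\rceil,\qquad m=\ell\Delta^j,\qquad N=Km,\qquad D=Np.$$
Thus $\ell=O(1)$, $m\ge d$ and $mp\ge D_0$. Also $N\le n/8$: this is clear if $\ell=1$, and otherwise $m\le2D_0/p=o(n)$.

**Colors.** In each of $G$ and $H$, take $\ell$ *left seeds* and $\ell$ *right seeds* of each of $K$ colors. The algorithm enumerates all choices. The *row color* of a vertex is the least color of a left seed joined to it by a walk of length $j$, if there is one. Column colors are defined in the same way from the right seeds. Each color class has at most $m$ vertices.

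Let $R$ be the submatrix of $A(G)-p(J-\mathrm{Id})$ with row-colored rows and column-colored columns. Arrange it by color and pad each class with zeros to size $m$, so that $R$ is $N\times N$. Form $R_H$ from the adjacency matrix $A(H)$ in the same way.

For the analysis, choose all seeds independently and uniformly, and use the same seeds in $G_0$, $G$ and $H$. Define colors and a matrix $R_0$ from $G_0$ as for $G$, except that only vertices at $G_0$-distance at least $j$ from every seed receive colors. In each graph, a given vertex is row-colored with probability at most $N/n$. The same holds for column colors.

**Step 1: many common edges are colored consistently.** Consider the bipartite graph of ordered pairs $(x,y)$ with $xy\in F$ and $y\in I$. Repeatedly delete vertices of degree below $\delta d/4$. This leaves a graph $F'$ with at least $\delta nd/2$ edges and minimum degree at least $\delta d/4$.

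By (2) and $d^j\le n$, we have $\operatorname{tr}A_0^{2j}=O(d^{2j}+nd^j)=O(nd^j)$. So all but $\delta n/16$ vertices $x$ satisfy $\sum_s(A_0^j)_{xs}^2\le C_1d^j$. At least $\delta nd/4$ edges $(x,y)$ of $F'$ have two such endpoints. Fix one of them.

At least $(\delta d/4)^j$ walks of length $j$ in $F$ start at $x$. By Cauchy–Schwarz, they have at least $(\delta d/4)^{2j}/(C_1d^j)$ distinct endpoints. Discard the $o(d^j)$ endpoints within $G_0$-distance $j-1$ of $x$ or $y$. This leaves a set $S_x$ of at least $c_0\Delta^j$ vertices.

Let $B_x$ be the union of the radius-$j$ balls about $x$ in the three graphs and the radius-$(j-1)$ ball about $y$ in $G_0$. Then $|B_x|\le4\Delta^j$. With probability at least
$$K\ell\cdot\frac{c_0\Delta^j}{n}\Big(1-\frac{4\Delta^j}n\Big)^{K\ell}\ge\frac{c_0N}{2n},$$
exactly one left seed lies in $B_x$, and it lies in $S_x$. The corresponding event for $y$ and the right seeds is independent of this one. When both occur, $x$ has the same row color in all three graphs, and $y$ has the same column color in all three.

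Let $\mathcal X$ be the set of left vertices of $F'$ having the same row color in all three graphs. Let $\mathcal Y$ be the set of vertices having the same column color in all three. The number $X_F$ of edges of $F'$ in $\mathcal X\times\mathcal Y$ then satisfies $\mathbb EX_F\ge c_1N^2p$, where $c_1=\delta c_0^2/16$. Put
$$\kappa_1=40\kappa/c_1,\qquad\delta_1=c_1/(8\kappa_1),\qquad z=\sqrt{2\kappa_1Np}.$$
Take $\lambda$ from Proposition 6 for $\delta_1$, and let $K=\lceil(C_0/\lambda)^2\rceil$. The algorithm runs Proposition 6 on
$$U=R^{f,f}/z,\qquad V=R_H^{f,f}/z,$$
where $f$ indicates the color. It skips the seed choice if either norm exceeds $\sqrt N$.

**Step 2: expansion.** Let $X_0$ count the entries of $R_0$ that are edges of $G_0$. Call the seeds *good* if
$$X_0\le2N^2p\quad\text{and}\quad\operatorname{dist}(R_0^{f,f}/z,\mathcal K_\lambda)\le\delta_1\sqrt N/8.$$
For fixed seeds, explore $G_0$ breadth first, revealing all pairs with an endpoint within distance $j-1$ of a seed. This determines the colors in $G_0$, and it reveals no pair of colored vertices.

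Split $R_0$ into its entries $(x,y)$ with $x<y$ and those with $x>y$. Lemma 8(b) applies to each part, and $z\ge2\sqrt{2Np}$. Conditionally, $X_0$ has mean at most $N^2p$ and variance at most $2N^2p$. So the seeds are good whp, and $\mathbb E[X_0\mathbf 1_{\rm bad}]=o(N^2p)$ by Cauchy–Schwarz. By Markov's inequality, whp $G_0$ satisfies
$$\mathbb E_{\rm seeds}[X_0\mathbf 1_{\rm bad}]=o(N^2p).$$
This property involves $G_0$ alone. Fix such a $G_0$.

**Step 3: choosing the seeds.** Since $X_F\le X_0$, Steps 1 and 2 show that, with probability at least $c_1/5$, the seeds are good and $X_F\ge c_1N^2p/2$.

Let $X_G$ and $X_H$ count the entries of $R$ and $R_H$ that are edges. Let $X_E$ count the entries of $R$ that are pairs of $E$. Let $Y_E$ count the ordered pairs $(x,y)$ with $xy\in E$ and $x$ row-colored in $G$. Left and right seeds are independent, so
$$\mathbb E(X_G+X_H)\le2\kappa N^2p,\qquad\mathbb EX_E\le2\eta N^2p,\qquad\mathbb EY_E\le2\eta nD.$$
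For small $\eta$, Markov's inequality lets us fix good seeds with
$$X_F\ge c_1N^2p/2,\quad X_G+X_H\le\kappa_1N^2p,\quad X_E\le\sqrt\eta\,N^2p,\quad Y_E\le\sqrt\eta\,nD.$$
In particular $\|U\|_F,\|V\|_F\le\sqrt N$.

Let $\Pi_1$ match the row of each $x\in\mathcal X$ in $R$ to its row in $R_H$. Let $\Pi_2$ do the same for the columns of $\mathcal Y$. For small $p_0$,
$$\langle\Pi_1^\top U\Pi_2,V\rangle\ge(X_F-pX_H)/z^2\ge\delta_1N.$$
The colors of $\mathcal X$ and $\mathcal Y$ agree in $G$ and $G_0$. So $\Pi_1^\top U\Pi_2$ is within $\sqrt{X_E}/z\le\eta^{1/4}\sqrt N$ of a restriction and relabeling of $R_0^{f,f}/z$. By (K2), its distance to $\mathcal K_\lambda$ is at most $\delta_1\sqrt N/4$ for small $\eta$.

After discarding padding positions, Proposition 6 yields a list $L_0$ of at most $C_2N$ pairs of row-colored vertices. It contains $(x,x)$ for all $x$ in some $\mathcal X'\subseteq\mathcal X$ with $c_2N\le|\mathcal X'|\le N$.

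**Step 4: spreading the list.** Each $x\in\mathcal X'$ has at least $\delta d/4$ neighbors in $I$ in the graph $F$. With $c_3=c_2\delta/8$, and using (2) for the second bound,
$$\sum_{y\in I}\deg_F(y,\mathcal X')\ge2c_3nD,\qquad\sum_y\deg_F(y,\mathcal X')^2\le\|A_0\mathbf 1_{\mathcal X'}\|^2\le C_3nD^2.$$
Put $c_4=c_3^2/(4C_3)$. By Cauchy–Schwarz, there is a set $I^*\subseteq I$ of at least $4c_4n$ vertices with $\deg_F(y,\mathcal X')\ge c_3D$.

For a vertex $y'$ of $H$, define
$$T(y')=\{x:(x,x')\in L_0\text{ for some }H\text{-neighbor }x'\text{ of }y'\}.$$
Then $\sum_{y'}|T(y')|\le C_2\kappa nD$. With $C_4=C_2\kappa/c_4$, at most $c_4n$ vertices have $|T(y')|>C_4D$. The algorithm forms
$$L_1=\{(y,y'):|T(y')|\le C_4D,\ \deg_G(y,T(y'))\ge c_3D\}.$$
This list contains $(y,y)$ for all but $c_4n$ vertices $y\in I^*$. To shorten it, we use the following fact, with $k=\lceil96C_4/c_3\rceil$.

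*Claim. Whp, for every set $T$ with $|T|\le C_4D$, fewer than $k$ vertices have at least $c_3D/2$ neighbors in $T$ in $G_0$.*

To prove the claim, we may take $|T|=u:=\lceil C_4D\rceil$. Any $k$ offending vertices give at least $t=\lceil kc_3D/4\rceil\ge12u$ edges among at most $ku$ pairs. For small $p_0$, this has probability at most $(ekup/t)^t\le p^{t/2}$. Since $u\ge D\ge np^2$, there are at most $n^k(en/u)^u\le n^kp^{-3u}$ choices of the vertices and of $T$. The union bound is at most
$$n^kp^{t/4}\le(np^{c_3D/16})^k.$$
If $p\le n^{-1/3}$, this is $o(1)$ once $D_0\ge96/c_3$. Otherwise it is $o(1)$ because $D\ge n^{1/3}$. This proves the claim.

Call $y$ *spoiled* if pairs of $E$ join it to at least $c_3D/2$ row-colored vertices of $G$. For small $\eta$, the bound on $Y_E$ allows at most $c_4n$ spoiled vertices. By the claim, $L_1$ has at most $kn$ pairs whose first coordinate is unspoiled.

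The algorithm deletes from $L_1$ all pairs whose first coordinate occurs in more than $k/c_4$ pairs, and outputs the rest. This affects at most $c_4n$ unspoiled vertices. The output has size at most $kn/c_4$ and contains $(y,y)$ for at least $c_4n$ vertices $y\in I^*$. ∎

## 6. Optimizing over the lists

The next lemma combines subspace enumeration (see [ABS]) with the exact matching algorithm of Mulmuley, Vazirani and Vazirani [MVV]. Given a graph with polynomially bounded integer edge weights and a target, that algorithm finds a matching of exactly the target weight, if one exists, in randomized polynomial time. It is usually stated for perfect matchings, and adding dummy vertices gives this form.

**Lemma 11.** *Let $A,B$ be admissible, let $d>0$, and let $\varepsilon,c,C,k$ be constants. Write $|A|$ for the entrywise absolute value. Suppose that:*

1. *the rows of $|A|$ sum to at most $3d$, and $\operatorname{tr}|A|^{2k}\le(Cd)^{2k}$;*
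2. *$|x^\top Ay|\le\varepsilon nd$ for all $x,y\in[-1,1]^n$;*
3. *we are given polynomially many lists of size at most $Cn$, and whenever $\operatorname{val}(\pi;I,I')\ge\varepsilon nd$, some list contains at least $cn$ pairs $(i,\pi i)$ with $i\in I$.*

*Then $\operatorname{val}$ can be maximized within $14\varepsilon nd$ in randomized polynomial time.*

*Proof.* Let $\pi$ be optimal. Start with $L=\emptyset$, and throughout let $I=\{i:(i,\pi i)\notin L\}$. While $\operatorname{val}(\pi;I,I')\ge\varepsilon nd$ for some $I'$, add to $L$ the list given by hypothesis 3. This stops after at most $1/c$ steps, and then
$$\operatorname{val}(\pi;I^c,I^c)=\operatorname{val}(\pi)-\operatorname{val}(\pi;I,[n])-\operatorname{val}(\pi;I,I^c)\ge\operatorname{val}(\pi)-2\varepsilon nd.$$
The algorithm tries every union of at most $1/c$ lists, so it tries this $L$.

Delete all pairs whose first coordinate occurs in more than $b=C/(c\varepsilon)$ pairs. This affects at most $\varepsilon n$ vertices, and so costs at most $6\varepsilon nd$. On the remaining list, define $Q_{(i,j),(i',j')}=A_{ii'}B_{jj'}$. The indicator vector $x^*$ of the remaining pairs of $\pi$ satisfies
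$$x^{*\top}Qx^*\ge\operatorname{val}(\pi)-8\varepsilon nd.$$

Counting closed walks gives $\operatorname{tr}Q^{2k}\le b^{2k}\operatorname{tr}|A|^{2k}\le(bCd)^{2k}$. So $\|Q\|\le bCd$, and only $r\le(bC/\varepsilon)^{2k}$ eigenvalues exceed $\varepsilon d$ in absolute value. Round the entries of the corresponding unit eigenvectors to multiples of $1/n$.

The *fingerprint* of a matching in $L$ is the vector of inner products of its indicator with these $r$ rounded vectors. There are $n^{O(r)}$ fingerprints. Writing the $r$ coordinates as digits in a large base encodes the fingerprint as a single polynomially bounded integer weight. By [MVV], we can find a matching for every attainable fingerprint.

Let $x$ be the one with the fingerprint of $x^*$. Both vectors have norm at most $\sqrt n$, and their inner products with each of the $r$ eigenvectors differ by at most 2. Hence
$$|x^\top Qx-x^{*\top}Qx^*|\le2\varepsilon nd+O(d\sqrt n).$$

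Finally, complete $x$ to a uniformly random permutation. The expected change in value is a sum of three bilinear forms of the kind in hypothesis 2, so it is at least $-3\varepsilon nd$. The method of conditional expectations finds a completion that is this good. Output the best permutation found. ∎

**Proof of Theorem 2.** Apply Lemma 11 with $d=n$ and $k=1$. Hypothesis 1 is immediate. Hypothesis 2 holds for $\eta\le\varepsilon/2$, because $\|Z\|=O(\sqrt n)$ whp. Hypothesis 3 is Proposition 9 with $S=[n]$. All exponents are polynomial in $1/\varepsilon$. Rescale $\varepsilon$. ∎

**Proof of Theorem 1.** Assume (2), and put $\kappa=\lceil4/\varepsilon^2\rceil$. In $G$ and in $H$, delete all edges at vertices of degree above $\kappa d$. At such a vertex of $G$, at least half of the edges are not in $G_0$, so $G$ loses at most $4\eta nd$ edges. The graph $H$ has at most $\varepsilon n/2$ such vertices. So every overlap changes by at most $(\varepsilon+O(\eta))nd$.

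Consider the convex set of admissible matrices $\hat A$ with nonnegative entries, row sums at most $2d$, and $\|\hat A-p(J-\mathrm{Id})\|\le C_*\sqrt d$. It contains $A_0$. Compute a member $\hat A$ closest to $A(G)$ in the entrywise $\ell_1$ norm. It is within $O(\eta nd)$ of both $A(G)$ and $A_0$ in that norm. Put $A=\hat A-p(J-\mathrm{Id})$ and $B=A(H)$. Then
$$\operatorname{val}(\pi)=2\operatorname{ov}(\pi)-2p\,e(H)+O(\eta nd).$$

We check the hypotheses of Lemma 11. Entrywise, $|A|\le\hat A+pJ$. This matrix has row sums at most $3d$, and it is within $O(\sqrt d)$ of a rank-one matrix in operator norm. With $k=\lceil1/\gamma\rceil$,
$$\operatorname{tr}|A|^{2k}=O(d^{2k}+nd^k)=O(d^{2k}).$$
This is hypothesis 1. Hypothesis 2 follows from $\|A\|=O(\sqrt d)$.

For hypothesis 3, take $p_0$ from Proposition 10 with $\delta=\varepsilon/2$. If $p\le p_0$, use that proposition together with
$$\operatorname{val}(\pi;I,I')\le\sum_{y\in I}\deg_F(y)+O(\eta nd).$$
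If $p>p_0$, use Proposition 9 with $\delta=\varepsilon p_0$ and $Z=A_0-p(J-\mathrm{Id})$, noting that $\|A-Z\|_F^2=O(\eta n^2)$. Take $\eta$ small and rescale $\varepsilon$. ∎

## 7. Recovering a hidden permutation

In the analysis of both algorithms we relabel so that $\pi=\mathrm{id}$.

**Proof of Corollary 3.** The overlap of the clean graphs under a permutation $\sigma$ is
$$\sum_e(A(G_0)_e-p)(A(H_0)_{\sigma e}-p)$$
plus a quantity that does not depend on $\sigma$. The summands are bounded by one and have variance at most $p$. Their dependency graph has maximum degree two, so they split into three families of independent variables. Since $np\ge n^\gamma$, Bernstein's inequality and a union bound show that whp all $n!$ sums are within $o(n^2p)$ of their means.

If $\sigma$ has $xn$ fixed points, the mean is $x^2W+O(np)$. Each edit changes $\operatorname{ov}(\mathrm{id})-\operatorname{ov}(\sigma)$ by at most one. So the output of Theorem 1, run with accuracy $\varepsilon'$, satisfies
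$$(1-x^2)W\le\theta W+(\eta+\varepsilon'+o(1))n^2p.$$
Taking $\varepsilon'$ and $\eta$ small proves the first claim.

For the second, let the adversary delete from $H_0$ each common edge independently with probability $\rho/(p+\rho(1-p))$. Each pair is then an edge of $H$ with probability $p(1-\rho)$, whether or not it is an edge of $G_0$. So the observations are independent of $\pi$. Whp this uses $(1+o(1))W/(1-p)$ edits, which is less than $\theta W$. ∎

**Proof of Theorem 4.** Let $A^0,B^0$ be the sign matrices of the clean inputs, and $A,B$ those of the observed inputs, all with zero diagonal. By Sheppard's arcsine formula, corresponding clean signs have correlation $\rho'\ge0.63\rho$. Let $Q_1,Q_2$ index the corrupted minors, and put $S=[n]\setminus(Q_1\cup Q_2)$. Rows and columns indexed by $S$ are uncorrupted in both matrices.

Two estimates hold whp. With $\circ$ denoting the entrywise product, the first is the standard Wigner bound
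$$\|A^0\circ B^0-\rho'J\|=O(\sqrt n).\tag{3}$$
The second is that, for all permutations $\sigma,\tau$ and sets $I,I'$ such that $\sigma$ has no fixed point in $I$,
$$\Big|\sum_{i\in I,\,k\in I'}A^0_{ik}B^0_{\sigma i,\tau k}\Big|=O(n^{3/2}\sqrt{\log n}).\tag{4}$$
Indeed, only terms with $k=\sigma i$ can have nonzero mean, and each independent pair $(A^0_e,B^0_e)$ affects at most four terms. The bounded differences inequality and a union bound give (4).

*Producing candidates.* Let $\beta<1/4$, so that $|S|>n/2$. By (3), Proposition 9 applies with $Z=A^0$, $I=I'=S$ and $\delta=\rho'/5$. So some list of size at most $Cn$ contains $(s,s)$ for all $s$ in a set $S'\subseteq S$ with $|S'|\ge cn$.

From each list, sample $\ell=O(\log n)$ pairs $(s_t,s_t')$ uniformly with replacement. Give the pair $(i,j)$ the score $\ell^{-1}\sum_tA_{is_t}B_{js_t'}$. Take a maximum matching among the pairs with score at least $\rho'/2$, and complete it to a candidate permutation.

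For the list above, all samples are of the form $(s,s)$ with $s\in S'$ with probability at least $(c/C)^\ell=n^{-O(1)}$. Given this, Hoeffding's inequality shows that whp every score is within $\rho'/8$ of
$$\mu(i,j)=|S'|^{-1}\sum_{s\in S'}A^0_{is}B^0_{js}.$$
By (3), $\mu(i,i)\ge3\rho'/4$ for all but $O(1)$ vertices. By (4), any matching has only $O(\sqrt{n\log n})$ pairs with $i\ne j$ and $\mu(i,j)\ge\rho'/4$. So after polynomially many repetitions, whp some candidate has $O(\sqrt{n\log n})$ errors.

*Selecting a candidate.* Write $B^\sigma_{ik}=B_{\sigma i,\sigma k}$. Accept $\sigma$ if there is $x\in[0,1]^n$ with
$$\sum_ix_i\ge n/2,\qquad\|\operatorname{diag}(x)(A\circ B^\sigma-\rho'J)\|\le n^{4/5}.$$
This is a semidefinite program. A candidate with $O(\sqrt{n\log n})$ errors is accepted with $x=\mathbf 1_S$. This follows from (3), since the errors change the matrix by $O(n^{3/4}\log^{1/4}n)$ in Frobenius norm.

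Conversely, suppose $\sigma$ is accepted, and let $I$ be its set of errors. The rows in $S_\sigma=\{k\notin Q_1:\sigma k\notin Q_2\}$ are uncorrupted in both $A$ and $B^\sigma$. They carry $x$-weight at least $(1/2-2\beta)n$. Testing the norm bound on $\mathbf 1_{S_\sigma}$ and $\mathbf 1_I$ gives
$$\Big|\sum_{k\in S_\sigma,\,i\in I}x_k(A^0_{ik}B^0_{\sigma i,\sigma k}-\rho')\Big|\le n^{9/5}.$$
By convexity, (4) also holds with weights $x_k\in[0,1]$. Hence $\rho'(1/2-2\beta)n|I|=O(n^{9/5})$, so $|I|=O(n^{4/5})$. This proves part 1.

*Exact recovery.* Let $\sigma$ be an accepted candidate. For all $i,j$, the sum $\sum_kA_{ik}B_{j,\sigma k}$ is within $4\beta n+o(n)$ of $\sum_kA^0_{ik}B^0_{jk}$. Whp the latter equals $\rho'n\mathbf 1_{i=j}+o(n)$ for all $i,j$. If $\beta\le\rho/13$, then $8\beta<\rho'$, so maximizing the first sum over $j$ recovers every vertex. This proves part 2.

*Impossibility.* Let $\beta>1/4$, and fix $w>0$ with $w+(1-w)/4<\min(\beta,1)$. Partition $[n]$ into a set $P_0$ of size $\lceil wn\rceil$ and four nearly equal sets $P_1,\dots,P_4$. Let $\sigma$ permute $P_0$ cyclically and fix all other vertices.

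Consider the following law for the observations. Both matrices vanish on $P_0\times P_0$. The other entries form independent $\rho$-correlated Gaussian pairs. For $i\in P_0$ and $k\in P_3\cup P_4$, the partner of $X_{ik}$ is $Y_{\sigma i,k}$. For every other pair $\{i,k\}$, it is $Y_{ik}$.

If $\pi=\mathrm{id}$, the adversary produces this law using $Q_1=P_0\cup P_3$ and $Q_2=P_0\cup P_4$. It resamples $X$ on $P_0\times P_3$ given $Y$, resamples $Y$ on $P_0\times P_4$ given $X$, and zeroes both on $P_0\times P_0$. If $\pi=\sigma$, it produces the same law in the same way, using $Q_1=P_0\cup P_1$ and $Q_2=P_0\cup P_2$. So in one of the two cases, any estimator makes at least $wn/2$ errors with probability at least $1/2$. ∎
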